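\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bd}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

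\title[Spaces of Lagrangian tori]{From holomorphic disks to the homotopy type\\ of spaces of Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of Lagrangian tori Hamiltonian isotopic to the Clifford torus in $\CP^2$ is weakly homotopy equivalent to the $PU(3)$-orbit of that torus. We obtain the analogous result for the Chekanov torus, and for the monotone fibre of every toric del Pezzo surface.

For a Vianna torus whose three Markov numbers exceed one, we show that the corresponding space has infinite fundamental group. All these results follow from a computation of the compactly supported symplectomorphism group of the complement of a monotone almost toric fibre.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
The Lagrangian knot problem \cite{EP97} asks for the connected components of a space of Lagrangian submanifolds. Its parametric version asks for the homotopy type of each component. In dimension four, answers are known for Lagrangian planes standard at infinity, by Eliashberg and Polterovich \cite{EP96}, and in several cases for spheres and projective planes; see Coffey \cite{Co05} and Hind, Pinsonnault and Wu \cite{HPW16}.

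For a torus $L$ in a closed symplectic four-manifold $X$, less is known. Write
$$\Orb(L)=\{\phi(L):\phi\in\Ham(X)\}$$
for its Hamiltonian orbit, with the $C^\infty$ topology. Loops in $\Orb(L)$ have been studied through their action on $H_1(L)$, see \cite{Ya09,ASW22,BCL26}. We are not aware of an earlier computation of $\pi_1\Orb(L)$ itself, or of the higher homotopy groups, even for the Clifford torus $L_{Cl}\subset\CP^2$.

Since $\Ham(\CP^2)\simeq PU(3)$ by Gromov's theorem, the natural guess is that every family of Clifford tori can be deformed to a family of isometric copies of the standard one. We prove this:
$$\Orb(L_{Cl})\simeq PU(3)/N,$$
where $N$ is the normaliser of the maximal torus. The same guess turns out to be correct for the Chekanov torus, and wrong for infinitely many Vianna tori. What decides the matter is the singularities of the toric surface to which $L$ is associated.

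\subsection{Almost toric context}
\label{subsec:context}
Consider a compact convex polygon
$$\Delta=\{x\in\R^2:\langle v_i,x\rangle\le 1\text{ for all }i\in\Z/n\},$$
where $v_i\in\Z^2$ are the primitive outward normals to its edges, in anticlockwise order. Let $w_i$ be the vertex between the edges $i$ and $i+1$. Let $U$ be the toric symplectic orbifold of $\Delta$ with its torus fixed points removed. Near $w_i$, it is part of a toric symplectic cone over a lens space, whose Liouville field is the radial field $x-w_i$.

Suppose that for each $i$ we are given a complete Liouville manifold $M_i$ with compact skeleton, such that the complement of the skeleton is identified with this cone, compatibly with the Liouville fields. Gluing a neighbourhood of the skeleton of each $M_i$ to $U$ produces a closed symplectic manifold $(X,\omega)$. Let $L\subset U\subset X$ be the fibre over $0$.

\begin{definition}
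We call $(X,L)$ a \emph{monotone smoothing} of $\Delta$ with \emph{fillings} $M_i$ if $\omega=\mu/2$ on $H_2(X,L;\Z)$, where $\mu$ is the Maslov class.
\end{definition}

The monotone fibre of a toric del Pezzo surface is an example, with all $M_i=\C^2$. So is the monotone fibre of each of the almost toric fibrations on del Pezzo surfaces in \cite{Vi16,Vi17}. To see this, one slides the nodes close to the vertices; the $M_i$ are then Milnor fibres of cyclic quotient $T$-singularities \cite{Ev23}.

In particular, the Vianna torus $L_{p_1,p_2,p_3}\subset\CP^2$ of a Markov triple, $p_1^2+p_2^2+p_3^2=3p_1p_2p_3$, is obtained from the triangle of $\CP(p_1^2,p_2^2,p_3^2)$. Its fillings are completed rational homology balls $B_{p,q}$ with $p=p_1,p_2,p_3$. The triples $(1,1,1)$ and $(1,1,2)$ give the Clifford and the Chekanov torus; for the latter see \cite{Wu15,OU16}.

\subsection{Main results}
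The symbol $\simeq$ denotes weak homotopy equivalence. Groups $\Symp_c$ of compactly supported symplectomorphisms carry the usual direct limit topology, so that a compact family has a common compact support. Compact families will always be assumed smooth, which can be arranged by a small perturbation. The following is our main theorem.

\begin{theorem}
\label{th:main}
Let $(X,L)$ be a monotone smoothing with fillings $M_1,\ldots,M_n$. Then
$$\Symp_c(X\setminus L)\simeq\prod_{i=1}^n\Symp_c(M_i).$$
The equivalence shrinks the supports into neighbourhoods of the skeleta by the Liouville flows, and extends by the identity.
\end{theorem}

\begin{example}
The group $\Symp_c(\CP^2\setminus L_{Cl})$ is weakly contractible, because $\Symp_c(\C^2)$ is \cite{Gr85}. The cubic surface is a monotone smoothing of a toric surface with three $A_2$-singularities. By \cite{Ev11,Wu14}, the complement of the resulting torus has $\Symp_c\simeq \mathrm{Br}_3\times \mathrm{Br}_3\times \mathrm{Br}_3$, a product of braid groups.
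\end{example}

Let $\Symp(X,L)$ be the group of symplectomorphisms preserving $L$ as a set, and $\Aut(\Delta)\subset GL(2;\Z)$ the group of symmetries of the polygon.

\begin{theorem}
\label{th:toric}
Let $L$ be the monotone fibre of a monotone toric four-manifold $X$. The inclusion $T^2\rtimes\Aut(\Delta)\subset\Symp(X,L)$ is a weak homotopy equivalence, and $\Orb(L)$ has the following weak homotopy type:
$$
\begin{array}{c|ccccc}
X&\CP^2&S^2\times S^2&\mathrm{Bl}_1\CP^2&\mathrm{Bl}_2\CP^2&\mathrm{Bl}_3\CP^2\\ \hline
\Orb(L)&PU(3)/N&\RP^2\times\RP^2&\RP^2&\mathrm{pt}&\mathrm{pt}
\end{array}
$$
\end{theorem}

For instance, $\pi_1\Orb(L_{Cl})$ is the symmetric group $S_3$, and a loop of Clifford tori is contractible precisely when it acts trivially on $H_1(L_{Cl})$. Exotic tori can behave differently.

\begin{theorem}
\label{th:exotic}
The following holds in $\CP^2$.
\begin{itemize}
\item[(i)] If $L$ is the Chekanov torus, then $\Symp(\CP^2,L)\simeq O(2)$ and $\Orb(L)\simeq PU(3)/O(2)$.
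\item[(ii)] If $L=L_{p_1,p_2,p_3}$ with all $p_i\ge2$, then $\pi_1\Orb(L)$ has an element of infinite order. It is represented by a Hamiltonian isotopy whose final map is the identity near $L$. In particular, $\Orb(L)$ is not weakly equivalent to a homogeneous space of $PU(3)$.
\end{itemize}
\end{theorem}

The first triple covered by (ii) is $(2,5,29)$.

\begin{remark}
The proof uses that certain disks on $L$ have minimal area, and that their boundary classes positively span $H_1(L;\R)$. It does not apply to general non-monotone tori, nor to the Clifford torus in $\C^2$.
\end{remark}

\subsection{Proof idea}
Each edge of $\Delta$ gives a circle of Maslov index~2 disks on $L$, which sweep out a solid torus. The union $K$ of these solid tori cuts $X$ into chambers, one for each $M_i$. We have to deform any family of symplectomorphisms fixed near $L$ into a family fixed near $K$.

Seen as holomorphic planes in $X\setminus L$, the disks cannot break and are automatically regular. They therefore survive any change of the almost complex structure, in families of any dimension. This moves the image of $K$ back to $K$ by a smooth isotopy through symplectic disks.

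That isotopy need not be symplectic, since the characteristic foliation of a solid torus has a return map which changes along the way. To correct it, we inflate along a single closed 2-form concentrated near $K$. The form is cohomologous to $\omega$, so after rescaling the inflation changes neither $X$ nor $L$. It gives enough room near $K$ to cut off the error.

\subsection*{Structure of the paper}
Section~\ref{sec:appl} deduces Theorems~\ref{th:toric} and~\ref{th:exotic} from Theorem~\ref{th:main}. Section~\ref{sec:prelim} introduces the solid tori and the inflating form, and recalls what we need about punctured curves. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}.

\subsection*{Related work}
The study of symplectomorphism groups through their action on configurations of holomorphic curves goes back to Gromov \cite{Gr85}; we follow the general scheme of \cite{AM00,Co05,Ev11}. Inflation is due to Lalonde and McDuff \cite{LM96}.

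Circle families of planes in the complement of a torus, and the straightening of their ends, are taken from Dimitroglou Rizell, Goodman and Ivrii \cite{DGI16}. That paper, and the work of Cieliebak and Schwingenheuer \cite{CS19}, also use inflation to correct monodromy when isotoping a single torus. A decomposition into chambers is used in the recent preprint \cite{LT26} to determine the Markov triple of a torus in $\CP^2$; we do not rely on its results. For monotone toric fibres, the homological monodromy was determined by Augustynowicz, Smith and Wornbard \cite{ASW22}. Theorem~\ref{th:toric} identifies the kernel of the monodromy action.

\section{Spaces of Lagrangian tori}
\label{sec:appl}

\subsection{Two fibrations}
Let $(X,L)$ be a monotone smoothing. Denote by $\Symp_1(X,L)\subset\Symp(X,L)$ the subgroup acting trivially on $H_1(L)$; it is a union of components.

For $v\in\Z^2$, choose a Hamiltonian on $M_i$ equal to $\langle v,x\rangle$ outside a compact set. Its time-one map is compactly supported. We call its class
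$$\tau_{i,v}\in\pi_0\Symp_c(M_i)$$
the \emph{boundary twist} along $v$.

\begin{lemma}
\label{lem:fib}
{\rm(i)} The map $\Ham(X)\to\Orb(L)$ is a Serre fibration.

{\rm(ii)} There is a homotopy fibration
\begin{equation}
\label{eq:fib}
\textstyle\prod_i\Symp_c(M_i)\to\Symp_1(X,L)\to T^2,
\end{equation}
whose connecting map sends $v\in\pi_1(T^2)$ to $(\tau_{i,v})_i$.
\end{lemma}

\begin{proof}
A Lagrangian torus close to $L$ is the graph of a closed 1-form $\alpha$. In passing from $L$ to this graph, the area of a disk with boundary class $\pm v_i$ changes by $\pm\alpha(v_i)$. The $v_i$ span, so the graph is monotone only if $\alpha$ is exact. Cutting off a primitive of $\alpha$ gives local sections in (i).

Restriction to $L$ maps $\Symp_1(X,L)$ to $\Diff_0(L)$, and $\Diff_0(L)$ retracts to the translations $T^2$ \cite{EE69}. Restriction is a Serre fibration, because an isotopy of $L$ lifts to a Hamiltonian isotopy of $T^*L$, which can be cut off. The fibre consists of the $\phi$ fixing $L$ pointwise.

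In a Weinstein neighbourhood, conjugate such a $\phi$ by the fibrewise dilation by $t\in(0,1]$. The resulting path of germs extends smoothly to the identity at $t=0$. It fixes $L$, so it is generated by Hamiltonians vanishing on $L$. Cutting them off deforms any compact family in the fibre into $\Symp_c(X\setminus L)$, and elements of that subgroup stay in it. So the fibre is weakly equivalent to $\Symp_c(X\setminus L)$, and Theorem~\ref{th:main} gives (\ref{eq:fib}).

Finally, the loop $v$ is lifted by the flow of a Hamiltonian equal to $\langle v,x\rangle$ away from the skeleta. This computes the connecting map.
\end{proof}

We shall also use that the mod~2 count of Maslov index~2 holomorphic disks through a point of $L$, in each boundary class, is invariant under $\Symp(X,L)$.

\subsection{Toric fibres}
\begin{proof}[Proof of Theorem~\ref{th:toric}]
All $M_i$ equal $\C^2$, so the first term of (\ref{eq:fib}) is weakly contractible. Hence the torus action gives a weak equivalence $T^2\to\Symp_1(X,L)$. By Cho and Oh \cite{CO06}, the boundary classes with odd disk count are, up to an overall sign, the $v_i$. So $\Symp(X,L)$ acts on $H_1(L)$ through $\Aut(\Delta)$. Every element of $\Aut(\Delta)$ is realised by a toric symmetry, which proves the first claim.

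For the five manifolds in the table, $\Ham(X)$ is weakly equivalent to its compact subgroup
$$H=PU(3),\quad SO(3)\times SO(3),\quad U(2),\quad T^2,\quad T^2,$$
respectively \cite{Gr85,AM00,LP04,Ev11}. The elements of $\Aut(\Delta)$ acting trivially on $H_2(X)$ form the groups $S_3$, $(\Z/2)^2$, $\Z/2$, $1$, $1$. These are the Weyl groups of $H$, and are realised by the normaliser $N_H$ of $T^2$ in $H$. It follows that $N_H$ is weakly equivalent to the stabiliser of $L$ in $\Ham(X)$. By Lemma~\ref{lem:fib}(i) and the five lemma, $H/N_H\to\Orb(L)$ is a weak equivalence.
\end{proof}

\subsection{Exotic tori in the projective plane}
\begin{proof}[Proof of Theorem~\ref{th:exotic}]
(i) The fillings are $\C^2$, $\C^2$ and $T^*\RP^2$. By \cite{Ev11}, $\Symp_c(T^*\RP^2)\simeq\Z$, generated by the Dehn twist. This is the boundary twist along the circle action given by the geodesic flow. So the connecting map $\Z^2\to\Z$ of (\ref{eq:fib}) is onto. It follows that $\Symp_1(\CP^2,L)$ is connected and aspherical, and that its fundamental group embeds in $\pi_1(T^2)$ as a subgroup of rank one.

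We may use the model
$$L=\{|z_1|=|z_2|,\ z_1z_2/z_0^2\in\gamma\},$$
where $\gamma\subset\C^*$ is a suitable embedded circle not enclosing $0$. It is preserved by the subgroup $O(2)\subset PU(3)$ generated by $\mathrm{diag}(1,e^{it},e^{-it})$ and the swap of $z_1$ and $z_2$. The circle acts freely on $L$, so it gives a primitive class in $\pi_1(T^2)$. Hence it is weakly equivalent to $\Symp_1(\CP^2,L)$.

The convex hull of the boundary classes with odd disk count is a triangle with sides of affine lengths $1,1,2$ \cite{Au07}. It has at most one non-trivial symmetry, and the swap realises one. Therefore $O(2)\simeq\Symp(\CP^2,L)$. The statement about $\Orb(L)$ follows as before, since $\Symp(\CP^2)=\Ham(\CP^2)\simeq PU(3)$.

(ii) We first check that $B_{p,q}$ has a boundary twist of infinite order when $p\ge2$. Its universal cover is the Milnor fibre of the $A_{p-1}$-singularity \cite{LeM14}. Choose $v$ whose circle action lifts to a non-zero multiple of the weighted homogeneous circle action on the link. The twist along $v$ then lifts to a non-zero power of the corresponding boundary twist of the Milnor fibre.

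That twist is a power of the Milnor monodromy. By Seidel \cite[Section~4]{Se00}, the monodromy of a weighted homogeneous isolated surface singularity has infinite order in $\pi_0\Symp_c$ if the sum of the weights is not $1$. Here the sum is $1+1/p$. Compactly supported isotopies lift to the cover, so the twist of $B_{p,q}$ has infinite order too.

Taking such a twist in each filling gives a subgroup $\Z^3\subset\prod_i\pi_0\Symp_c(M_i)$. By (\ref{eq:fib}), the kernel of the map from this product to $\pi_0\Symp(\CP^2,L)$ is a quotient of $\Z^2$. So some $\phi\in\Symp_c(\CP^2\setminus L)$ has infinite order in $\pi_0\Symp(\CP^2,L)$. A Hamiltonian isotopy from the identity to $\phi$ defines a loop in $\Orb(L)$. The connecting map of Lemma~\ref{lem:fib}(i) takes this loop to $[\phi]$, so the loop has infinite order. Homogeneous spaces of $PU(3)$ have finite fundamental groups.
\end{proof}

\section{Preparations}
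\label{sec:prelim}
From now on, $(X,L)$ is an arbitrary monotone smoothing. Over the interior of $\Delta$ we use action-angle co-ordinates $(x,\theta)$, with $\theta\in\R^2/\Z^2$ and $\omega=d\langle x,d\theta\rangle$.

\subsection{Solid tori and chambers}
Choose a point $q_i$ in the interior of the $i$th edge, so that $0$ lies in the interior of the convex hull $Q$ of the $q_i$. For example, write $0=\sum c_iw_i$ with all $c_i>0$, and put $q_i=(c_{i-1}w_{i-1}+c_iw_i)/(c_{i-1}+c_i)$.

Let $e_i$ be the primitive anticlockwise vector along the $i$th edge, and $\ell_i>0$ the affine length of that edge. Define $a_i,y_i,\psi_i$ and the closed 1-form $d\varphi_i$ by
$$x=a_iq_i+y_ie_i,\qquad \psi_i=\langle e_i,\theta\rangle\in\R/\Z,\qquad d\varphi_i=\langle q_i,d\theta\rangle.$$
Then $\omega=da_i\wedge d\varphi_i+dy_i\wedge d\psi_i$. The $i$th edge lies in $\{a_i=1\}$, and $(y_i,\psi_i)$ extends over its interior as a submersion with symplectic fibres. Put
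$$D_{i,c}=\{y_i=0,\ \psi_i=c,\ 0\le a_i\le1\},\qquad V_i=\bigcup_{c\in\R/\Z}D_{i,c},\qquad K=\bigcup_iV_i.$$
Each $D_{i,c}$ is a symplectic disk of area $1$. Each $V_i$ is a solid torus with boundary $L$, and different $V_i$ meet only along $L$.

The complement $X\setminus K$ is a disjoint union of \emph{chambers} $C_i$, lying over the convex quadrilaterals with vertices $0,q_i,w_i,q_{i+1}$. The chamber $C_i$ is an open subset of $M_i$. The backward Liouville flow preserves it, and eventually carries any compact subset of $M_i$ into it. Conjugation by this flow shows that $\Symp_c(C_i)\to\Symp_c(M_i)$ is a weak equivalence. So Theorem~\ref{th:main} amounts to the following.

\begin{theorem}
\label{th:K}
The inclusion $\Symp_c(X\setminus K)\subset\Symp_c(X\setminus L)$ is a weak homotopy equivalence.
\end{theorem}

\subsection{The inflating form}
Let $W=\{|x|<r_0\}$ be a small neighbourhood of $L$. For small $\delta>0$, the \emph{slabs}
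$$S_i=\{|y_i|<\delta,\ a_i>0\}\setminus W$$
are disjoint and stay away from the vertices of $\Delta$.

\begin{lemma}
\label{lem:eta}
For any such $W$ and $\delta$, there are a closed 2-form $\eta$ on $X$ and a smooth isotopy $g_\lambda$ of $X$, $\lambda\ge0$, with $g_0=\id$, such that:
\begin{itemize}
\item[(i)] $\omega\wedge\eta\ge0$ and $\eta\wedge\eta\ge0$;
\item[(ii)] outside $W$, the form $\eta$ is supported in the slabs, and on $S_i$ it equals $h_i(y_i)\,dy_i\wedge d\psi_i$, where $h_i\ge0$, $h_i(0)>0$ and $\int h_i=\ell_i$;
\item[(iii)] $g_\lambda(L)=L$, $g_\lambda(K)=K$, and $g_\lambda^*\omega=(\omega+\lambda\eta)/(1+\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
The polygons $\Delta+tQ$, $t\ge0$, exhaust the plane. The boundary of $\Delta+tQ$ consists of the translates of the edges of $\Delta$ by the respective $tq_i$, and of the segments $w_i+t[q_i,q_{i+1}]$. So the exterior of $\Delta$ is tiled by half-strips, swept out by the $i$th edge in the direction $q_i$, and by sectors with apex $w_i$.

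Define a continuous map $R\colon\R^2\to\Delta$ to be the identity on $\Delta$, the projection along $q_i$ on the $i$th half-strip, and the constant $w_i$ on the $i$th sector. Its derivative on these regions is $I$, $P_i=e_i\otimes dy_i$ and $0$, respectively. Let $\tilde R$ be the convolution of $R$ with a radial mollifier of small support. At every point,
$$D\tilde R=\alpha I+\beta P_i+\gamma P_{i+1}$$
for some $i$ and some $\alpha,\beta,\gamma\ge0$. The trace of this matrix is non-negative. Its determinant equals
$$\alpha^2+\alpha(\beta+\gamma)+\beta\gamma\det(e_i,e_{i+1})\det(dy_i,dy_{i+1}).$$
Now $dy_i$ is a positive multiple of $\det(q_i,\cdot)$, and both $\det(e_i,e_{i+1})$ and $\det(q_i,q_{i+1})$ are positive. So the determinant is non-negative as well.

For small $\epsilon>0$, put
$$m(x)=\tilde R(x/\epsilon),\qquad \eta=d\langle m(x),d\theta\rangle.$$
Outside $W$, the map $m$ is locally constant away from the slabs, with values $w_i$. On $S_i$ it has the form $q_i+H_i(y_i)e_i$, where $H_i$ is non-decreasing, has total increase $\ell_i$, and equals $y_i/\epsilon$ near zero. Thus $\eta$ extends smoothly to $X$, by zero near the skeleta, and (ii) holds with $h_i=H_i'$. Property (i) follows from
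$$\omega\wedge\eta=\tfrac12\tr(Dm)\,\omega^2,\qquad \eta\wedge\eta=\det(Dm)\,\omega^2.$$

Define
$$g_\lambda(x,\theta)=\Big(\frac{x+\lambda m(x)}{1+\lambda},\ \theta\Big).$$
Near the $i$th edge, this divides $1-a_i$ by $1+\lambda$ and reparametrises $y_i$, so it extends smoothly over the edge. Near $w_i$ it is the Liouville flow for time $-\log(1+\lambda)$, so it extends over the skeleton. The formula for $g_\lambda^*\omega$ is immediate.

By (i), $g_\lambda$ is a local diffeomorphism. It is homotopic to the identity, hence a diffeomorphism. Near the ray through $q_i$ we have $R=\min(a_i,1)q_i+y_ie_i$, so $m$ maps $[0,q_i]$ to itself and fixes its endpoints. Therefore $g_\lambda$ preserves $L$ and each $V_i$.
\end{proof}

\begin{corollary}
\label{cor:area}
Every class $B\in H_2(X\setminus L;\Z)$ satisfies
$$\omega(B)=\sum_i\ell_i\,(B\cdot D_{i,c}),$$
where the intersection numbers do not depend on $c$.
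\end{corollary}

\begin{proof}
Choose $W$ disjoint from a cycle representing $B$. By (iii), $\eta$ is cohomologous to $\omega$. By (ii), $\eta(B)$ is the stated sum.
\end{proof}

\subsection{Almost complex structures}
Choose a smooth closed curve $\Sigma\subset\R^2$ of positive curvature, inscribed in $\Delta$, which near each $q_i$ coincides with an ellipse $\{a_i^2+\kappa y_i^2=1\}$. This is possible for large $\kappa$. The form $\langle x,d\theta\rangle$ is a Morse-Bott contact form on $\Sigma\times T^2$. Its Reeb flow over $x\in\Sigma$ is linear, in the direction of the outward normal to $\Sigma$. So there is one circle of closed orbits in each non-zero class of $H_1(T^2)$, and there are no other closed orbits. A punctured neighbourhood of $L$ is a negative end modelled on this contact manifold.

Fix a compatible cylindrical almost complex structure $J_{cyl}$ on this end which, on a conical neighbourhood of the ray through $q_i$, is given by
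\begin{equation}
\label{eq:J}
J_{cyl}\,\bd_{a_i}=\rho^{-1}\bd_{\varphi_i},\qquad J_{cyl}\,\bd_{y_i}=\kappa\rho^{-1}\bd_{\psi_i},\qquad \rho=(a_i^2+\kappa y_i^2)^{1/2}.
\end{equation}
This structure is dilation-invariant, sends the Liouville field to the Reeb field, and preserves the contact planes. So it does extend to a cylindrical one.

Let $\J$ be the space of $\omega$-tame almost complex structures on $X\setminus L$ equal to $J_{cyl}$ near $L$. Fix $J_0\in\J$ for which all $D_{i,c}\setminus L$ are holomorphic. Each of them is a plane asymptotic to a simple Reeb orbit, which we call $\gamma_{i,c}$.

\subsection{Punctured curves}
\label{subsec:facts}
A finite energy $J$-holomorphic curve in $X\setminus L$, with $J\in\J$, defines a class in $H_2(X,L;\Z)$. If it is non-constant, its area is a positive integer by monotonicity. We use the following standard results.

\smallskip
\noindent{\it Compactness} \cite{BEHWZ}. Given a compact family in $\J$, a sequence of planes of bounded area has a subsequence converging to a genus zero building. Its top level lies in $X\setminus L$ and carries all the area. Its other levels lie in $\R\times\Sigma\times T^2$.

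\smallskip
\noindent{\it Positivity} \cite[Appendix~E]{MS12}. Isolated intersections of holomorphic curves count positively, and therefore persist under perturbation. A simple curve which is a limit of embedded curves is embedded.

\smallskip
\noindent{\it Automatic transversality} \cite{We10}. An immersed plane of Maslov index~2 has index $0$ and normal Chern number $-1$ when its asymptotic orbit is fixed. It has index $1$ and normal Chern number $0$ when the orbit is allowed to move. It is regular for both problems, for every $J\in\J$. In the second problem, a non-zero element of the kernel of the normal operator vanishes nowhere.

\smallskip
\noindent{\it Asymptotics} \cite{HWZ96,Bo02}. Near its puncture, a plane asymptotic to $\gamma_{i,c}$ is a graph over $D_{i,c}$ of the form
\begin{equation}
\label{eq:graph}
\psi_i=c+F,\qquad y_i=a_iG.
\end{equation}
The functions $F,G$ and their derivatives in $(\log a_i,\varphi_i)$ decay exponentially as $\log a_i\to-\infty$. In a compact smooth family of regular planes, the decay is uniform, and also holds for the derivatives in the parameters.

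\smallskip
To \emph{straighten} the end of a plane means to multiply $F$ and $G$ by a cut-off function of $\log a_i+T$, with $T$ large, which vanishes near the puncture; compare \cite[Section~5]{DGI16}. The result closes up to a disk with boundary on $L$ that agrees with $D_{i,c}$ near $L$. By the decay estimates, it is symplectic for large $T$.

\section{Proof}
\label{sec:proof}
This section proves Theorem~\ref{th:K}, and with it Theorem~\ref{th:main}.

\subsection{Uniqueness of the standard planes}
\begin{lemma}
\label{lem:unique}
The only $J_0$-holomorphic plane of area $1$ asymptotic to $\gamma_{i,c}$ is $D_{i,c}\setminus L$.
\end{lemma}

\begin{proof}
Suppose $u$ is another one. Straightening its end and subtracting $D_{i,c}$ gives a class $B\in H_2(X\setminus L;\Z)$ with $\omega(B)=0$. Take any $j$ and any $c'\ne c$. We can straighten so close to the puncture that $D_{j,c'}$ is not met in the process. Then
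$$B\cdot D_{j,c'}=u\cdot D_{j,c'}\ge0.$$
By Corollary~\ref{cor:area}, all these numbers vanish. So $u$ is disjoint from $D_{i,c'}$ for every $c'\ne c$. It is then disjoint from $D_{i,c}$ too, because an intersection would persist for nearby $c'$.

It follows that $y_i$ has no zeros on an end $E\cong(-\infty,0]\times S^1$ of $u$, which we take inside the region where (\ref{eq:J}) holds. On the other hand, $y_i\to0$ at the puncture. Let $\nu>0$ be a small regular value of $|y_i|$ on $E$. Then $\{|y_i|\ge\nu\}$ is a compact surface, bounded by $\bd E$ and by the non-empty level set $Z=\{|y_i|=\nu\}$.

Since $\psi_i\to c$ at the puncture, $\int_{\bd E}d\psi_i=0$. By Stokes' theorem, $\int_Zd\psi_i=0$. But (\ref{eq:J}) gives
$$d\psi_i\circ J_0=\kappa\rho^{-1}dy_i.$$
As $u$ is holomorphic, $d\psi_i$ is therefore non-zero and of constant sign along $Z$ with its boundary orientation. This is a contradiction.
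\end{proof}

\subsection{Planes for all almost complex structures}
\begin{proposition}
\label{prop:planes}
For all $J\in\J$ and all $i,c$, there is exactly one embedded $J$-holomorphic plane $u^J_{i,c}$ of area $1$ asymptotic to $\gamma_{i,c}$. These planes depend smoothly on $(J,c)$, and for fixed $J$ they are pairwise disjoint. For fixed $J$ and $i$, they foliate an embedded open solid torus in $X\setminus L$.
\end{proposition}

\begin{proof}
We first rule out breaking. Consider a limit building of planes of area $1$ asymptotic to $\gamma_{i,c}$. Areas are positive integers, so its top level has a single non-constant component, which is simple.

The genus is zero, so each connected piece of the union of the lower levels is attached to that component along exactly one orbit. No closed Reeb orbit is null-homologous in $\Sigma\times T^2$. Hence each such piece has a free negative end. The building has only one free end, so the top component is a plane, and its orbit is homologous to $\gamma_{i,c}$. The two orbits then have the same period. So the lower levels have zero contact area and are trivial, and the limit is again a plane asymptotic to $\gamma_{i,c}$.

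Among these planes, being embedded is a closed condition by positivity. It is an open condition because the ends are graphs (\ref{eq:graph}). Embedded planes of area $1$ have Maslov index~2, so they are regular. Consequently, over any path in $\J$, they form a finite covering of the parameter interval. The space $\J$ is path connected, and Lemma~\ref{lem:unique} shows that the covering has one sheet. Regularity gives the smooth dependence.

Two planes with different $(i,c)$ have disjoint asymptotic orbits. Their intersection number is therefore constant along a path from $J_0$ to $J$. It is zero for $J_0$, so the planes are disjoint by positivity.

Finally, the normal variation of $u^J_{i,c}$ with respect to $c$ is not identically zero, since the orbit moves. So it vanishes nowhere. The planes thus sweep out a proper injective immersion of $S^1\times\C$ in $X\setminus L$.
\end{proof}

For a compact family of $J$, straighten all the planes $u^J_{i,c}$ using one sufficiently large $T$. Near $L$, the functions $F$, $G$ and their first derivatives, including those in $c$, are small. So the straightened disks still foliate embedded solid tori, disjoint away from $L$. Near $L$ these agree with the $V_i$, disk by disk. If over a compact set of parameters the planes already agree with the $D_{i,c}$ on a fixed neighbourhood of $L$, then for large $T$ they are unchanged.

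\subsection{A smooth isotopy}
To prove Theorem~\ref{th:K}, take $k\ge0$ and a family
$$\phi_s\in\Symp_c(X\setminus L),\quad s\in D^k,\qquad\text{with }\phi_s\in\Symp_c(X\setminus K)\text{ for }s\in\bd D^k.$$
We must deform it into $\Symp_c(X\setminus K)$, relative to $\bd D^k$. Below, the words `near $L$' and `near $K$' refer to neighbourhoods independent of all parameters.

\begin{lemma}
\label{lem:smooth}
There are diffeomorphisms $f_{s,t}$ of $X$, for $(s,t)\in D^k\times[0,1]$, equal to the identity near $L$, such that:
\begin{itemize}
\item[(i)] $f_{s,t}=\phi_s$ if $t=1$ or $s\in\bd D^k$;
\item[(ii)] $f_{s,0}$ is the identity near $K$;
\item[(iii)] $f_{s,t}^*\omega$ is positive on every disk $D_{i,c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Join $J_{s,0}=J_0$ to $J_{s,1}=(\phi_s)_*J_0$ using a pointwise contraction of the space of tame structures to $J_0$. Then $J_{s,t}\in\J$, and $J_{s,t}=J_0$ near $K$ when $s\in\bd D^k$. Let $D^{s,t}_{i,c}$ be the disks obtained by straightening the planes of Proposition~\ref{prop:planes} for $J_{s,t}$. By uniqueness, they equal $\phi_s(D_{i,c})$ when $t=1$, and $D_{i,c}$ when $t=0$ or $s\in\bd D^k$.

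Choose a smooth family of embeddings $\iota_{s,t}$ of a neighbourhood of $K$ into $X$, equal to the identity near $L$, which take each $D_{i,c}$ to $D^{s,t}_{i,c}$. We claim that this can be done with
$$\iota_{s,1}=\phi_s,\qquad \iota_{s,t}=\id\ \text{ if }t=0\text{ or }s\in\bd D^k.$$
Two choices of the germ of $\iota_{s,t}$ differ by an element of the group $\Gamma$ of germs of diffeomorphisms along $K$ which are the identity near $L$ and preserve each $D_{i,c}$. So it suffices to check that $\Gamma$ is weakly contractible.

The restriction of an element of $\Gamma$ to $V_i$ is a loop of compactly supported diffeomorphisms of the open disk. By Smale's theorem \cite{Sm59}, such loops form a weakly contractible space. A germ which fixes $V_i$ pointwise preserves its co-orientation, being the identity near $L$. It can be contracted linearly to the identity in a product neighbourhood of $V_i$. This proves the claim.

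Cut off the velocity field of the isotopy $t\mapsto\iota_{s,t}$, and integrate it from $t=1$ with initial value $\phi_s$. The resulting $f_{s,t}$ agrees with $\iota_{s,t}$ near $K$, and has the required properties.
\end{proof}

Put $\omega_{s,t}=f_{s,t}^*\omega$. Integrating Cartan's formula from $t=1$ gives a family of 1-forms $\alpha_{s,t}$ with $\omega_{s,t}=\omega+d\alpha_{s,t}$. It satisfies the first three of the following conditions.
\begin{itemize}
\item[(A)] $\omega+d\alpha_{s,t}$ is symplectic;
\item[(B)] $\alpha_{s,t}$ vanishes near $L$;
\item[(C)] $\alpha_{s,t}=0$ if $t=1$ or $s\in\bd D^k$;
\item[(D)] $\alpha_{s,0}$ vanishes near $K$.
\end{itemize}

We can arrange (D) as well. The form $\alpha_{s,0}$ is closed near $K$ and zero near $L$, and
$$H^1(K,L;\R)=\textstyle\bigoplus_iH^1(V_i,\bd V_i;\R)=0.$$
So near $K$ it equals $db_s$ for a unique function $b_s$ vanishing near $L$. Extend $b_s$ to $X$ using a fixed cut-off, and replace $\alpha_{s,t}$ by $\alpha_{s,t}-(1-t)\,db_s$.

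\subsection{Inflation}
\begin{proposition}
\label{prop:inflate}
There is a homotopy $\alpha^r_{s,t}$, $r\in[0,1]$, through families satisfying {\rm(A)--(D)}, such that $\alpha^0_{s,t}=\alpha_{s,t}$, and $\alpha^1_{s,t}$ vanishes near $K$ for all $s,t$.
\end{proposition}

\begin{proof}
Choose $W$ such that all $\alpha_{s,t}$ vanish near its closure. By Lemma~\ref{lem:smooth}(iii) and compactness, we can choose $\delta$ so that in each slab $S_i$, all $\omega_{s,t}$ are positive on the level surfaces of $(y_i,\psi_i)$. Take $\eta$ and $g_\lambda$ from Lemma~\ref{lem:eta}. For a 1-form $\alpha$, define
$$I_\lambda(\alpha)=\frac{(g_\lambda)_*\alpha}{1+\lambda}.$$
By Lemma~\ref{lem:eta}(iii),
\begin{equation}
\label{eq:I}
g_\lambda^*\big(\omega+dI_\lambda(\alpha)\big)=\frac{\omega+d\alpha+\lambda\eta}{1+\lambda}.
\end{equation}
Since $g_\lambda$ preserves $L$ and $K$, the operation $I_\lambda$ preserves conditions (B), (C) and (D). It also preserves vanishing near $K$.

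We claim that $\omega_{s,t}\wedge\eta\ge0$. On $W$ we have $\omega_{s,t}=\omega$, so this is Lemma~\ref{lem:eta}(i). On the slabs it follows from the choice of $\delta$, and elsewhere $\eta=0$. As $\eta\wedge\eta\ge0$, the form $\omega_{s,t}+\lambda\eta$ is symplectic for all $\lambda\ge0$. By (\ref{eq:I}), the family $I_\lambda(\alpha_{s,t})$ satisfies (A). The first half of our homotopy is this family, with $\lambda$ increasing from $0$ to a number $\lambda_0$ chosen below.

Let $\chi\colon X\setminus W\to[0,1]$ be supported in the slabs, and given on $S_i$ by a function of $y_i$ which equals $1$ near $0$ and has compact support in $\{h_i>0\}$. For $u\in[0,1]$, put
$$\beta^u_{s,t}=(1-u\chi)\,\alpha_{s,t},\qquad \sigma=\omega+d\beta^u_{s,t},$$
where $\beta^u_{s,t}$ is extended by zero over $W$. The family $\beta^u_{s,t}$ satisfies (B)--(D), and $\beta^1_{s,t}$ vanishes near $K$.

Off the support of $\chi$ we have $\sigma=\omega_{s,t}$, so $\sigma+\lambda\eta$ is symplectic there. In the slabs, $\chi$ is constant on each level surface of $(y_i,\psi_i)$. So $\sigma$ restricts to such a surface as
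$$u\chi\,\omega+(1-u\chi)\,\omega_{s,t},$$
which is positive. Hence $\sigma\wedge\eta>0$ on the support of $\chi$. There we have
$$(\sigma+\lambda\eta)^2=\sigma^2+2\lambda\,\sigma\wedge\eta.$$
By compactness, this is positive for some $\lambda=\lambda_0$ and all $s,t,u$. The second half of the homotopy is $I_{\lambda_0}(\beta^u_{s,t})$, $u\in[0,1]$.
\end{proof}

\subsection{Concluding the proof}
Recall Moser's argument. A piecewise smooth path of 1-forms from $0$ to $\alpha$, along which $\omega+d(\cdot)$ is symplectic, determines a diffeomorphism $\Phi$ with $\Phi^*(\omega+d\alpha)=\omega$. It depends continuously on the path, and is the identity on any open set where all the 1-forms vanish.

First, let $\Phi_{s,t}$ be determined by the path $\alpha_{s,t'}$, with $t'$ decreasing from $1$ to $t$. By (B),
$$f_{s,t}\circ\Phi_{s,t}\in\Symp_c(X\setminus L).$$
This is a homotopy from $\phi_s$ to $f_{s,0}\circ\Phi_{s,0}$.

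Next, for $r\in[0,1]$, let $\Phi^r_s$ be determined by the following path from $0$ to $\alpha_{s,0}$. It runs through $\alpha^r_{s,t}$, with $t$ decreasing from $1$ to $0$, and then through $\alpha^{r'}_{s,0}$, with $r'$ decreasing from $r$ to $0$. Again
$$f_{s,0}\circ\Phi^r_s\in\Symp_c(X\setminus L),$$
and $\Phi^0_s=\Phi_{s,0}$.

When $r=1$, all 1-forms on this path vanish near $K$. For its first part this is Proposition~\ref{prop:inflate}, and for its second part it is condition (D). So $\Phi^1_s$ is the identity near $K$. The same holds for $f_{s,0}$ by Lemma~\ref{lem:smooth}(ii), and therefore
$$f_{s,0}\circ\Phi^1_s\in\Symp_c(X\setminus K).$$

For $s\in\bd D^k$, all the 1-forms are zero by (C), and $f_{s,t}=\phi_s$. So both homotopies are constant there. We have deformed the family $\phi_s$ into $\Symp_c(X\setminus K)$ relative to the boundary, for every $k\ge0$. This proves Theorems~\ref{th:K} and~\ref{th:main}.\qed

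\end{document}
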